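\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
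\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[A maximum principle for Archimedean zeta functions]{A maximum principle for the residue of the Archimedean zeta function at the minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davis, L\H{o}rincz and Yang found the location and the order of the first nontrivial pole of the Archimedean zeta function of a holomorphic function $f$. We prove that the leading Laurent coefficient at this pole, which is a positive measure, dominates the zeta functions of every holomorphic deformation of $f$. The bound holds uniformly up to the pole, with constant exactly one, and for arbitrary singularities. It follows that this coefficient is upper semicontinuous in families. We also show that complex oscillatory integrals are asymptotically largest on the central fiber, and we find the best constant in a complex van der Corput inequality in every dimension. The proofs combine a maximum principle, derived from the positivity of polarizations of Hodge modules, with a tensor power argument.
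\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a nonconstant holomorphic function on a ball $X\subseteq\C^n$ about the origin, with $f(0)=0$ and $df(0)=0$. For $\varphi\in C_c^\infty(X)$, the \emph{Archimedean zeta function} and its \emph{reduced} version are the meromorphic continuations of
\[
Z_f(\varphi;s)=\int|f(x)|^{2s}\varphi(x)\,dx,\qquad \tilde Z_f(\varphi;s)=\frac{Z_f(\varphi;s)}{\Gamma(s+1)}.
\]
Let $b_f(s)$ be the Bernstein--Sato polynomial of $f$ at the origin. Write $-\alpha$ for the largest root of $\tilde b_f(s)=b_f(s)/(s+1)$, so that $\alpha$ is the \emph{minimal exponent}, and write $m$ for the multiplicity of this root.

Davis, L\H{o}rincz and Yang \cite[Theorem 1.1]{DLY} proved that near the origin the largest pole of $\tilde Z_f$ is $-\alpha$, and that its order is $m$. Their argument shows (see Proposition \ref{prop:DLY}) that
\[
\mu_f(\varphi)=\lim_{s\to-\alpha}(s+\alpha)^m\tilde Z_f(\varphi;s)
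\]
is a positive measure whose support contains the origin. We call $\mu_f$ the \emph{residue measure}.

In this paper we extend their theorem from one function to holomorphic families, where the three data $\alpha$, $m$ and $\mu_f$ of the central fiber turn out to give the exact size of the zeta functions near $-\alpha$ (Theorem \ref{thm:zeta}). We deduce that the residue measure is semicontinuous (Corollary \ref{cor:usc}). Both results come from a theorem on oscillatory integrals (Theorem \ref{thm:osc}), which also yields an exact inequality for polynomial phases (Corollary \ref{cor:vdc}).

\subsection{Zeta functions in families}
A \emph{deformation} of $f$ is a function $f_z(x)$, holomorphic near $(x,z)=(0,0)$ in $\C^n\times\C^p$ for some $p$, with $f_0=f$. We impose no equisingularity condition and do not ask that $f_z(0)=0$.

\begin{thm}\label{thm:zeta}
For every deformation of $f$ there are neighborhoods $U$ of $0\in\C^n$ and $S$ of $0\in\C^p$ with the following property. If $\varphi\in C_c^\infty(U)$, then $\tilde Z_{f_z}(\varphi;s)$ is holomorphic on $\Re s>-\alpha$ for all $z\in S$, and
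\begin{equation}\label{eq:main}
\limsup_{\substack{z\to0,\ s\to-\alpha\\ \Re s>-\alpha}}(\Re s+\alpha)^m\,\bigl|\tilde Z_{f_z}(\varphi;s)\bigr|\le\mu_f(|\varphi|).
\end{equation}
Equality holds if $\varphi\ge0$.
\end{thm}

Here $z$ and $s$ approach their limits independently. The half-plane, the exponent $m$ and the measure on the right are all optimal, as one sees on the fiber $z=0$. That fiber is covered by \cite{DLY}, whose results we use and do not reprove.

By \eqref{eq:main}, every distributional limit of $\eps^m\tilde Z_{f_z}(\,\cdot\,;-\alpha+\eps)$ as $(z,\eps)\to0$ has the form $\theta\mu_f$ with $|\theta|\le1$. Letting $\eps\to0$ first, we get the following.

\begin{corollary}\label{cor:usc}
For small $z$, the pole of $\tilde Z_{f_z}$ at $-\alpha$ has order at most $m$ on $U$. If $\mu_z$ is the coefficient of $(s+\alpha)^{-m}$, then
\[
\limsup_{z\to0}\mu_z(\varphi)\le\mu_f(\varphi)\qquad\text{for all }0\le\varphi\in C_c^\infty(U).
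\]
\end{corollary}

The inequality can be strict even when $\alpha$ and $m$ are constant in the family (Example \ref{ex:cusp}).

Semicontinuity of $\alpha$ itself is due to Varchenko \cite{Var82} for isolated singularities and to Musta\c{t}\u{a}--Popa \cite{MP20} for algebraic families. For fixed $s$ in the range of absolute convergence, the stability of $Z_{f_z}$ was proved by Phong--Sturm \cite{PS} and Demailly--Koll\'ar \cite{DK}. For a single function, L\H{o}rincz--Yang \cite{LY} recently determined the orders of all but finitely many poles. These results do not compare the residues of different functions. To our knowledge, \eqref{eq:main} is new even for $\alpha<1$, where all the integrals converge absolutely.

\subsection{Oscillatory integrals}
For $\tau\in\C$ put
\[
I_f(\varphi;\tau)=\int e^{i\Re(\tau f(x))}\varphi(x)\,dx,
\]
and for $\gamma>0$ and $\ell\in\Z_{\ge1}$ put
\[
\Theta_{\gamma,\ell}(\tau)=|\tau|^{-2\gamma}(\log|\tau|)^{\ell-1},\qquad c_{\gamma,\ell}=\frac{4^\gamma\,\Gamma(\gamma)\,2^{\ell-1}}{(\ell-1)!}.
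\]

\begin{thm}\label{thm:osc}
In the setting of Theorem \ref{thm:zeta},
\[
\limsup_{z\to0,\ |\tau|\to\infty}\frac{|I_{f_z}(\varphi;\tau)|}{\Theta_{\alpha,m}(\tau)}\le c_{\alpha,m}\,\mu_f(|\varphi|).
\]
If $\varphi\ge0$, equality holds and is attained on the fiber $z=0$.
\end{thm}

Arnold \cite{Arn} asked whether the rate of decay of a real oscillatory integral persists uniformly under deformation of the phase. This is true in two variables by Karpushkin \cite{Kar}, and false in general by Varchenko \cite{Var76}. Uniform bounds for complex polynomial phases were studied by Wright \cite{Wri}. The point of Theorem \ref{thm:osc} is that over $\C$ a deformation cannot increase even the constant in front of the leading term. By scaling, this gives an inequality with no error term.

\begin{corollary}\label{cor:vdc}
Let $f$ be a polynomial with an isolated critical point at $0$, homogeneous of degree $1$ for positive weights $w_1,\dots,w_n$. If every monomial of the polynomial $h$ has weighted degree less than $1$, then
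\[
\Bigl|\int_{\C^n}e^{i\Re(f+h)}\,dx\Bigr|\le\int_{\C^n}e^{i\Re f}\,dx.
\]
The integrals are defined by inserting $\varphi(R^{-w_1}x_1,\dots,R^{-w_n}x_n)$, with $\varphi=1$ near $0$, and letting $R\to\infty$.
\end{corollary}

For a monic polynomial of degree $d\ge2$ in one variable, the bound is $4^{1/d}\pi\,\Gamma(1+\frac1d)/\Gamma(1-\frac1d)$. This is an oscillatory counterpart of P\'olya's bound for the area enclosed by a lemniscate. The real analogue fails for $d=3$, since the maximum of the Airy function is not at the origin.

For isolated singularities the parameter space can be dispensed with.

\begin{corollary}\label{cor:isolated}
If the critical point of $f$ at $0$ is isolated, then Theorems \ref{thm:zeta} and \ref{thm:osc} hold with $f_z$ replaced by an arbitrary $g\in\cO(X)$, and with $z\to0$ replaced by $\sup_X|g-f|\to0$.
\end{corollary}

We have not been able to decide whether Corollary \ref{cor:isolated} holds for non-isolated singularities. For these our proof needs finitely many parameters.

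\subsection{The maximum principle}
For a one-parameter family $H_t$ there is the identity
\begin{equation}\label{eq:laplace}
\Delta_t\,I_{H_t}(\varphi;\tau)=-|\tau|^2\,I_{H_t}(|\partial_tH|^2\varphi;\tau).
\end{equation}
If integrals with nonnegative amplitude were nonnegative, then $I_{H_t}$ would be superharmonic in $t$ for $\varphi\geq 0$. The polarization of vanishing cycles gives such positivity to leading order, provided that the rate of decay is less than the minimal exponent plus one \cite{DLY}. The right side of \eqref{eq:laplace} just misses this range. We pass to the phase $H(x,t_1t_2)+t_1^aw$, which gains $1/a$ in the minimal exponent and whose extra variables produce a Green kernel. The result is a mean value inequality on discs of radius $|\tau|^{-1/a}$ (Theorem \ref{thm:max}). Its kernel does not depend on the dimension, so it applies to all powers $|I|^{2k}$, and we let $k\to\infty$.

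This argument needs an a priori bound with the exact power of the logarithm. We obtain it from the restriction theorem for weighted Hodge ideals \cite{MP18,Ola} and from subanalytic geometry. Tame geometry was applied to oscillatory integrals in a related way in \cite{BGZZ}, and degenerations to Thom--Sebastiani sums appear in \cite{DM}.

\begin{example}\label{ex:cusp}
Let $\frac1p+\frac1q<\frac12$ and $f_z=x^2y^2+x^{p+1}+y^q+zx^p$. Then $(\alpha,m)=(\frac12,2)$ at the origin for every $z$. Write $|x|=e^{-a}$, $|y|=e^{-b}$ and $s=-\frac12+\eps$. For $z\ne0$ the double pole comes from the cone $2(a+b)\le\min(pa,qb)$ on which $x^2y^2$ dominates. The integral of $4\pi^2e^{-4\eps(a+b)}$ over this cone gives
\[
\mu_z=\tfrac14\pi^{3/2}\bigl(1-\tfrac2p-\tfrac2q\bigr)\delta_0.
\]
For $z=0$ one replaces $p$ by $p+1$, so the residue jumps up on the central fiber.
\end{example}

\subsection*{Outline of the paper}
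In \S\ref{sec:single} we restate the results of \cite{DLY} for oscillatory integrals. In \S\ref{sec:semi} we prove semicontinuity of the pair $(\alpha,m)$. In \S\ref{sec:arcs} we reduce questions about families to arcs, and \S\ref{sec:apriori} contains the a priori estimates. The maximum principle is proved in \S\ref{sec:max} and the main results in \S\ref{sec:proofs}.

\subsection*{Convention}
The symbols $dx$, $dt$, $d\tau$ denote Lebesgue measure, and $\hat\vartheta(u)=\int e^{i\Re(uw)}\vartheta(w)\,dw$. Subanalytic means globally subanalytic. Results of \cite{DLY} are quoted with the indexing of filtrations used there.

\section{Oscillatory integrals and the minimal exponent}\label{sec:single}

\begin{definition}
Let $h$ be holomorphic and nonconstant near a point $x$. The \emph{type} of $h$ at $x$ is the pair $(\alpha',m')$, where $-\alpha'$ is the largest root of the reduced Bernstein--Sato polynomial of $h-h(x)$ at $x$ and $m'$ is its multiplicity. We put $\alpha'=\infty$ if $dh(x)\ne0$. For $\alpha\in\Q_{>0}$ and $m\geq 1$, we say that $h$ is \emph{$(\alpha,m)$-mild} at $x$ if either $\alpha'>\alpha$, or $\alpha'=\alpha$ and $m'\le m$.
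\end{definition}

Mildness is an open condition on $x$. Indeed, nearby critical points have the same critical value, and their Bernstein--Sato polynomials divide the one at $x$.

\subsection{Asymptotic expansions}
\begin{thm}[\cite{Bar}]\label{thm:barlet}
Let $h$ be a nonconstant holomorphic function on a connected complex manifold, with no nonzero critical value on a compact set $L$. Let $\Psi$ be a smooth top form supported in $L$. The density of $h_*\Psi$ is smooth on $\C^*$. At $0$ it has a termwise differentiable asymptotic expansion in the functions
\[
t^\beta\bar t^{\beta'}(\log|t|)^k,\qquad \beta,\beta'\in\tfrac1N\Z,\quad \beta,\beta'>-1,\quad\beta-\beta'\in\Z,\quad0\le k\le N,
\]
where $N$ depends only on $h$ and $L$.
\end{thm}

By Fourier transform, $I_h(\varphi;\tau)$ then has a similar expansion at infinity in the functions $\tau^{-\beta}\bar\tau^{-\beta'}(\log|\tau|)^k$ with $\beta,\beta'>0$. Let $A_h(\varphi;R)$ be the mean of $I_h(\varphi;\tau)$ over $|\tau|=R$. It is real if $\varphi$ is real, and its expansion consists of the terms with $\beta=\beta'$.

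For any nonconstant $h$ with $I_h(\varphi;\tau)=O(|\tau|^{-2\gamma})$ we have
\begin{equation}\label{eq:mellin}
\tilde Z_h(\varphi;s)=\frac{4^s}{\pi\Gamma(-s)}\int_\C I_h(\varphi;\tau)\,|\tau|^{-2s-2}\,d\tau,\qquad-\gamma<\Re s<0.
\end{equation}
For $\Re s$ close to $0$, this follows from Fubini's theorem and the formulas
\[
|y|^{2s}=\frac1{\Gamma(-s)}\int_0^\infty e^{-v|y|^2}v^{-s-1}dv,\qquad e^{-v|y|^2}=\frac1{4\pi v}\int_\C e^{i\Re(\tau y)-|\tau|^2/4v}\,d\tau.
\]
It extends to the strip by analytic continuation. Thus the poles of $\tilde Z_h$ correspond to the terms of $A_h$. The leading term of $A_h$ is $c\,\Theta_{\gamma,\ell}$ exactly when the largest pole of $\tilde Z_h$ is $-\gamma$, with order $\ell$ and leading coefficient $c/c_{\gamma,\ell}$.

\subsection{Positivity}
The next statement is contained in \cite{DLY}, except that we need to record the sign.

\begin{prop}\label{prop:DLY}
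Let $h(x)=0$, let $h$ have finite type $(\alpha,m)$ at $x$, and let $g$ be holomorphic near $x$. For test functions $\varphi$ on a small neighborhood of $x$, one of the following holds.
\begin{enumerate}
\item No $\tilde Z_h(|g|^2\varphi;s)$ has a pole in $\Re s>-\alpha-1$.
\item There are $\gamma<\alpha+1$ and $\ell\ge1$ such that every $(s+\gamma)^\ell\tilde Z_h(|g|^2\varphi;s)$ is holomorphic on $\Re s\ge-\gamma$. Its value at $-\gamma$ is the integral of $\varphi$ against a positive measure whose support contains $x$.
\end{enumerate}
For $g=1$, case \textup{(2)} holds with $(\gamma,\ell)=(\alpha,m)$.
\end{prop}

\begin{proof}
Suppose that (1) fails on every neighborhood. By \cite[Theorem 1.6]{DLY} and its proof, the largest pole is $-\gamma$, where $\gamma=j+\beta<\alpha+1$ with $j\in\Z_{\ge0}$ and $0\le\beta<1$. Moreover, $g\otimes\partial_t^j$ defines a class in $F_{j+1}\gr_V^\beta\iota_+\cO$ that is nonzero at $x$, and $F_j\gr_V^\beta\iota_+\cO=0$. Let $\ell-1$ be the monodromy weight of this class at $x$.

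The central weight of $\gr^\beta_V\iota_+\cO$ is one less than the dimension. Hence, by \cite[Corollary 3.8]{DLY}, pairing the class with its image under $\N^{\ell-1}$ gives $(-1)^j$ times a positive measure whose support contains $x$.

The proof of \cite[Theorem 5.1]{DLY} identifies the leading coefficient of $Z_h(|g|^2\varphi;s)$ at $-\gamma$. If $\beta>0$, the order is $\ell$ and the coefficient is a positive multiple of this pairing. In that case $\Gamma(1-\gamma)$ has sign $(-1)^j$. If $\beta=0$, the order is $\ell+1$ and the coefficient is a negative multiple of the pairing. In that case the residue of $\Gamma(s+1)$ at $-j$ has sign $(-1)^{j-1}$. Either way (2) follows. The last assertion is \cite[Theorem 1.1]{DLY}.
\end{proof}

\begin{corollary}\label{cor:single}
Let $h(x)=0$ and let $h$ have finite type $(\alpha,m)$ at $x$. For $\varphi$ supported near $x$,
\[
I_h(\varphi;\tau)=\bigl(c_{\alpha,m}\,\mu_h(\varphi)+o(1)\bigr)\Theta_{\alpha,m}(\tau)\qquad(|\tau|\to\infty).
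\]
\end{corollary}

\begin{proof}
By \cite[Theorem 0.3]{Sai94}, $\tilde b_h$ is the microlocal $b$-function of $h$. So
\[
\tilde b_h(\tau\partial_\tau)\,e^{i\tau h/2}\in\tau^{-1}\sD[\tau\partial_\tau,\tau^{-1}]\,e^{i\tau h/2}.
\]
Multiply this relation by $e^{i\bar\tau\bar h/2}\varphi$ and integrate by parts. Let $\gamma_0$ be the least value of $\beta+\beta'$ occurring in the expansion of any $I_h(\varphi;\tau)$. We find that $\tilde b_h(\tau\partial_\tau)$ kills the terms with $\beta+\beta'=\gamma_0$, so these have $\beta\ge\alpha$. By conjugation they also have $\beta'\ge\alpha$. Hence all terms with $\beta+\beta'\le2\alpha$ have $\beta=\beta'=\alpha$, and these are given by \eqref{eq:mellin} and Proposition \ref{prop:DLY}.
\end{proof}

Oscillatory integrals multiply under sums of functions in separate variables. Taking product test functions in Corollary \ref{cor:single} gives the Thom--Sebastiani rule (compare \cite{Sai94}).

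\begin{corollary}\label{cor:TS}
If $h$ and $h'$ have types $(\alpha,m)$ and $(\alpha',m')$, then $h(x)\pm h'(x')$ has type $(\alpha+\alpha',m+m'-1)$.
\end{corollary}

We will use that $y^a$ (for $a\ge2$) and $t^aw$ (for $a\ge1$) have type $(1/a,1)$ at the origin.

\section{Restriction and semicontinuity}\label{sec:semi}

For algebraic functions, the next lemma and proposition can be extracted from Olano's work on weighted Hodge ideals \cite{Ola}, which builds on \cite{MP18,MP20}. We give the arguments because we need them for holomorphic functions.

Let $h$ be holomorphic on a manifold $Y$ of dimension $d$. The module $\cM_h=\cO_Y[1/h]$ underlies a mixed Hodge module with $W_d\cM_h=\cO_Y$. The quotient $\cM_h/\cO_Y$ is the cokernel of $\mathrm{var}\colon\phi_{h,1}\cO_Y\to\psi_{h,1}\cO_Y(-1)$, by \cite[Corollary 2.24]{Sai90}. Write $e_j=1\otimes\partial_t^j\in\iota_+\cO_Y$. In concrete terms, the map $\sum v_je_j\mapsto\sum j!\,v_jh^{-j-1}$ induces surjections
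\begin{equation}\label{eq:ev}
F_{k+1}W(\N)_r\gr_V^1\iota_+\cO_Y\longrightarrow F_kW_{d+1+r}(\cM_h/\cO_Y).
\end{equation}
In particular $F_k\cM_h\subseteq\cO_Yh^{-k-1}$.

\begin{lemma}\label{lem:hodge}
Let $h(y)=0$, $k\ge0$ and $r\ge1$. Then $h$ is $(k+1,r)$-mild at $y$ if and only if $h^{-k-1}\in F_kW_{d+1+r}\cM_h$ near $y$.
\end{lemma}

\begin{proof}
We have $b_{e_j}(s)=(s+1)\tilde b_h(s-j)$ by \cite[Proposition 2.8]{DLY}. By \cite[Theorem 2.4 and Corollary 2.7]{DLY}, mildness is therefore equivalent to
\begin{equation}\label{eq:mild}
e_k\in V^1\qquad\text{and}\qquad \N^r[e_{k+1}]=0\ \text{ in }\gr_V^0.
\end{equation}
If \eqref{eq:mild} holds, then $\N^{r+1}[e_k]=\mathrm{var}\,\N^r\mathrm{can}[e_k]=0$ in $\gr_V^1$. So $[e_k]\in W(\N)_r$, and \eqref{eq:ev} gives the claim.

Conversely, use \eqref{eq:ev} to lift $h^{-k-1}$ to $v=\sum_{j\le k}v_je_j\in V^1$ with $[v]\in W(\N)_r$. Then $v_k$ is a unit at $y$. The operator $t-h$ preserves $V^1$ and sends $e_j$ to $-je_{j-1}$. Applying it repeatedly to $v$ shows that $e_0,\dots,e_k\in V^1$.

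For $j<k$ we get $\mathrm{can}[e_j]=0$, so $[e_j]\in\ker\N\subseteq W(\N)_0$. Thus $[e_k]\in W(\N)_r\gr^1_V$, and applying $\mathrm{can}$ gives $[e_{k+1}]\in W(\N)_{r-1}\gr^0_V$. Since $F_{k+1}\gr_V^0=0$, this class lies in the lowest piece of the Hodge filtration. It is then killed by $\N^r$, by \cite[Lemma 3.7]{DLY}.
\end{proof}

\begin{prop}\label{prop:restriction}
Let $Y'\subseteq Y$ be a submanifold through $y$ on which $h$ is nonconstant. If $h|_{Y'}$ is $(\alpha,m)$-mild at $y$, then so is $h$.
\end{prop}

\begin{proof}
We may assume that $h(y)=0$ and that $Y'=\{\lambda=0\}$ is a hypersurface. Adding powers of new variables and using Corollary \ref{cor:TS}, we may also assume that $\alpha=k+1$ is an integer. Put $h'=h|_{Y'}$.

For a mixed Hodge module $\cM$ on $Y$, let $\mathcal R\cM$ be the cokernel of $\mathrm{var}\colon\phi_{\lambda,1}\cM(1)\to\psi_{\lambda,1}\cM$. Its underlying module is $\cM/\lambda\cM$, and $F_k\mathcal R\cM$ is contained in the image of $F_k\cM$. The functor $\mathcal R$ is right exact, and it sends weights $\ge w$ to weights $\ge w-1$ by \cite[Proposition 2.26]{Sai90}. Localizing $\cO_{Y'}=\mathcal R\cO_Y\to\mathcal R\cM_h$ along $h'$ gives an isomorphism of mixed Hodge modules $\cM_{h'}\cong\mathcal R\cM_h$.

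In the exact sequence
\[
\mathcal R(W_{d+1+m}\cM_h)\to\cM_{h'}\to\mathcal R(\cM_h/W_{d+1+m}\cM_h)\to0,
\]
the last term has weights $>d+m$. So $W_{d+m}\cM_{h'}$ lies in the image of the first map. By strictness and Lemma \ref{lem:hodge}, $(h')^{-k-1}$ lifts to a section $gh^{-k-1}$ of $F_kW_{d+1+m}\cM_h$. Since $g|_{Y'}=1$, the function $g$ is a unit, and we apply Lemma \ref{lem:hodge} again.
\end{proof}

\begin{prop}\label{prop:semi}
Let $G_z(x)$ be holomorphic near $(0,0)$. If $G_0$ is $(\alpha,m)$-mild at $0$, then $G_z$ is $(\alpha,m)$-mild at $x$ for all $(x,z)$ near $(0,0)$.
\end{prop}

\begin{proof}
As before we may assume that $\alpha\in\Z$. Replace $G$ by $G_z(x_0+x)-G_z(x_0)$, with $x_0$ as an extra parameter. Then $G_z(0)=0$, and only the point $x=0$ has to be considered. We show by induction on $\dim B$ that the claim holds for $z$ in any analytic germ $(B,0)$ in the parameter space. We may take $B$ irreducible and of positive dimension.

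Let $\pi\colon B'\to B$ be a resolution and put $h(x,z')=G_{\pi(z')}(x)$. By Proposition \ref{prop:restriction}, $h$ is mild along the compact set $\{0\}\times\pi^{-1}(0)$. After shrinking $B$, it is mild along $\{0\}\times B'$.

Let $B''\subseteq B'$ be the closed analytic set of $z'$ such that the fiber over $z'$ is characteristic for $\cM_h$ at $(0,z')$. Choose a Whitney stratification adapted to $\cM_h$ in which $\{0\}\times B'$ is a union of strata. The fibers are transverse to the open stratum of $\{0\}\times B'$, so $B''\ne B'$.

Noncharacteristic restriction commutes with $F_\bullet$, and with $W_\bullet$ up to the shift by the codimension \cite[Lemma 2.25]{Sai90}. By Lemma \ref{lem:hodge}, $G_{\pi(z')}$ is therefore mild at $0$ for $z'\notin B''$. The analytic set $\pi(B'')$ is covered by the induction.
\end{proof}

\section{Reduction to arcs}\label{sec:arcs}

We adapt the integration theory of Lion--Rolin and Cluckers--Miller \cite{LR,CM} so as to allow smooth amplitudes.

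\begin{definition}
A function on a subanalytic set $E$ is \emph{tame} if it is a finite sum of terms $c(w)\Psi(b(w))$. Here $c$ is a product of subanalytic functions and logarithms of positive subanalytic functions, $b\colon E\to\R^q$ is bounded and subanalytic, and $\Psi\in C^\infty(\R^q)$.
\end{definition}

Tame functions form an algebra, and tameness can be checked on a finite subanalytic partition.

\begin{prop}\label{prop:integration}
If $A$ is bounded and tame on $E\times(0,1)^N$, then $\int A(w,v)\,dv$ is tame on $E$.
\end{prop}

\begin{proof}
We may take $N=1$. Apply the preparation theorem \cite{LR,CM} to the subanalytic functions occurring in $A$, and discard the cells whose fibers are points. On each remaining cell, a substitution $v\mapsto\theta(w)\pm c(w)v^p$ makes the fibers into intervals $\eps(w)<v<1$, with either $\eps\equiv0$ or $\eps>0$. Each of our functions becomes $c(w)v^eU$ with $e\in\Z$, where $U$ and $\log|U|$ are smooth functions of $(b(w),\eps/v,v)$ for a bounded subanalytic map $b$.

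If such a function is bounded, then so is $c$ when $e\ge0$. When $e<0$, either $c=0$ or $c\eps^e$ is bounded. After enlarging $b$, a bounded function is thus itself smooth in $(b,\eps/v,v)$. It remains to treat
\[
F(b,\eps)=\int_\eps^1v^e(\log v)^l\,\Psi(b,\eps/v,v)\,dv.
\]
If $\eps\equiv0$, replace each such integral by its Hadamard finite part. This leaves their sum unchanged and is smooth in $b$.

Suppose that $\eps>0$. For any $M$, Taylor's formula writes $\Psi(b,\xi,v)$ as a finite sum of terms $\xi^j\Psi_j(b,v)$ and $v^j\Psi'_j(b,\xi)$, plus a remainder $(\xi v)^M\Psi''(b,\xi,v)$. By Taylor expansion in $v$, a term of the first kind contributes a function of the form
\begin{equation}\label{eq:form}
\eps^{-|e|-1}\sum_{i\le l+1}(\log\eps)^iF_i(b,\eps),\qquad F_i\text{ smooth up to }\eps=0.
\end{equation}
So does a term of the second kind, by the substitution $v\mapsto\eps/v$. The contribution of the remainder, and its derivatives of order at most $M/2$, are $O(\eps^{M/2-|e|-1})$. Since $M$ is arbitrary, Borel's lemma shows that $F$ has the form \eqref{eq:form}.
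\end{proof}

An \emph{arc} in $E$ is a real analytic map on $[0,\eps)$ that sends $(0,\eps)$ into $E$. Behavior along an arc always refers to $t\to0$.

\begin{prop}\label{prop:arcs}
Let $A$ be tame on a bounded subanalytic set $E$. Let $\varrho\colon E\to(0,\frac12]$ be subanalytic, let $l\in\Z_{\ge0}$, and put $B=A/|\log\varrho|^l$. Suppose that $B$ is bounded along every arc.
\begin{enumerate}
\item The function $B$ is bounded on $E$.
\item If $w_j\to w_0$ and $B(w_j)\to b$, then there are arcs tending to $w_0$ along which $B$ has limits arbitrarily close to $b$.
\end{enumerate}
\end{prop}

\begin{proof}
By rectilinearization \cite{Hir,Par}, $E$ is covered by the images of finitely many maps $(0,1)^q\to E$ with the following property. The coordinates, $\varrho$ and the subanalytic functions occurring in $A$ each pull back to zero, or to a Laurent monomial times an analytic unit on $[0,1]^q$. So we may assume that $E=(0,1)^q$ and that $A$ is a finite sum of terms $u^e(\log u)^\kappa\Psi(u)$, with $\Psi$ smooth on the closed cube. Also $|\log\varrho|\asymp1+\sum_{i\in D}|\log u_i|$, where $D$ indexes the variables dividing $\varrho$.

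Let $T_iA$ be the sum of the terms $u_i^j(\log u_i)^k$ with $j\le0$ in the expansion of $A$ as $u_i\to0$. The operators $T_i$ act by truncating Taylor series, so they commute. Consider arcs on which only $u_i$ varies. They show that $T_iA$ is a polynomial in $\log u_i$, and that it does not depend on $u_i$ if $i\notin D$. For a set $P$ of indices, put $T_P=\prod_{i\in P}T_i$. Then
\begin{equation}\label{eq:decomp}
A=\sum_{Q\subseteq P}\ \prod_{i\in P\setminus Q}(1-T_i)\,T_QA.
\end{equation}
The term indexed by $Q$ is a polynomial in the $\log u_i$ with $i\in Q\cap D$. By Taylor's formula its coefficients are $O(\prod_{i\in P\setminus Q}u_i^{1/2})$, as long as the variables outside $P$ stay away from $0$.

Take $u_i=t^{c_i}$ for $i\in P$, with positive integers $c_i$, and fix the other variables. Then $A=T_PA+o(1)$. Since the $c_i$ are arbitrary, $T_PA$ has total degree at most $l$ in the logarithms. This holds for every $P$, so \eqref{eq:decomp} with $P=\{1,\dots,q\}$ proves (1).

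For (2), we may assume that the sequence tends to $u^0\in[0,1]^q$. Let $P=\{i:u_i^0=0\}$. By \eqref{eq:decomp}, $B=T_PA/|\log\varrho|^l+o(1)$ as $u\to u^0$. If $P\cap D$ is empty, this has a limit at $u^0$. Otherwise, up to $o(1)$, it is a continuous function of the direction of the vector $(|\log u_i|)_{i\in P\cap D}$ in the closed positive orthant. The arcs given by $u_i=t^{c_i}$ for $i\in P$ and $u_i=(1-t)u_i^0$ for $i\notin P$ realize a dense set of directions.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

In this section $\Omega\subseteq\C^n$ and $S\subseteq\C^p$ are closed balls, and $G_z(x)$ is holomorphic near $\Omega\times S$. We assume that every $G_z$ is $(\alpha,m)$-mild at every point of $\Omega$. We fix $\varphi$ supported in the interior of $\Omega$ and write $\Theta=\Theta_{\alpha,m}$.

Fix a smooth function $0\le\omega\le1$, supported in $|u-1|<\frac12$ and equal to $1$ on $|u-1|\le\frac14$. For $y\in\C$ and $0<|r|\le\frac14$, define
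\begin{equation}\label{eq:J}
J(z,y,r)=\int\hat\omega\Bigl(\frac{G_z(x)-y}{r}\Bigr)\varphi(x)\,dx=\int e^{-i\Re(uy/r)}I_{G_z}(\varphi;u/r)\,\omega(u)\,du.
\end{equation}
The Schwartz function $\hat\omega$ extends smoothly to the Riemann sphere. Hence $J$ is tame by Proposition \ref{prop:integration}. Fourier inversion gives
\begin{equation}\label{eq:inversion}
I_{G_z}(\varphi;u/r)=\frac1{4\pi^2}\int e^{i\Re(u\xi)}J(z,r\xi,r)\,d\xi\qquad\text{for }|u-1|\le\tfrac14.
\end{equation}

\subsection{One parameter}
\begin{lemma}\label{lem:one}
Let $g_t(x)$ be holomorphic near $\Omega\times\{0\}$, let $a\in\Z_{\ge1}$, and let $\psi$ be a Schwartz function. Put $J(t)=\int\psi(g_t(x)/t^a)\varphi(x)\,dx$ for small $t\in\C^*$.
\begin{enumerate}
\item Either $J(t)=O(|t|^M)$ for all $M$, or there are $\gamma$, $k$ and a nonzero trigonometric polynomial $P$ such that
\[
J(t)=|t|^\gamma\,\bigl|\log|t|\bigr|^k\bigl(P(t/|t|)+o(1)\bigr).
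\]
\item If $\psi=\hat\omega$ and $g_0$ is $(\alpha,m)$-mild on $\Omega$, then $J(t)=O(\Theta(t^{-a}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Principalize the ideal $(g,t^a)$ by a proper modification that is an isomorphism over $t\ne0$. Then $g/t^a$ becomes a holomorphic map to the sphere, so $\psi(g/t^a)$ becomes smooth. After a cutoff in $t$, the function $J$ is the density of the pushforward of a smooth top form under $t$. Now apply Theorem \ref{thm:barlet}.

(2) By a partition of unity, we may assume that $\varphi$ is supported very near a point $x_0$. Consider the family
\[
\Phi_\lambda(x,x',t,w)=g_{\lambda t}(x)-g_{\lambda t}(x')+t^aw
\]
at the point $(x_0,x_0,0,0)$. By Corollary \ref{cor:TS}, $\Phi_0$ is $(2\alpha+\frac1a,2m-1)$-mild. By Proposition \ref{prop:semi} so is $\Phi_\lambda$ for small $\lambda\ne0$. Rescaling $t$ and $w$ shows that the same holds for $\Phi_1$.

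Choose $\vartheta$ with small support such that $\hat\vartheta\ge0$ everywhere and $\hat\vartheta\ge1$ on $|u|\le2$; a convolution square will do. Choose $\chi\ge0$ with small support and equal to $1$ near $0$. The oscillatory integral of $\Phi_1$ with amplitude $\varphi(x)\overline{\varphi(x')}\chi(t)\vartheta(w)$ equals $\int|I_{g_t}(\varphi;\tau)|^2\hat\vartheta(\tau t^a)\chi(t)\,dt$. So Corollary \ref{cor:single} gives
\[
\int_{|\tau t^a|\le2}|I_{g_t}(\varphi;\tau)|^2\,dt\le C|\tau|^{-2/a}\Theta(\tau)^2.
\]
By Cauchy--Schwarz and the substitution $u=\tau t^a$, we get
\[
\int_{\eps<|t|<2\eps}|J(t)|^2dt\le C\eps^{2a}\int_{|\tau|\asymp\eps^{-a}}\int_{|\tau t^a|\le2}|I_{g_t}(\varphi;\tau)|^2\,dt\,d\tau\le C'\eps^2\,\Theta(\eps^{-a})^2.
\]
In view of (1), this bound on the mean square implies the pointwise bound.
\end{proof}

\subsection{Nonstationary phase}
\begin{lemma}\label{lem:nonstat}
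Let $T\subseteq\C^N$ and $E$ be compact subanalytic sets. Let $F_w(v)$ be real analytic near $T\times E$ and holomorphic in $v$, and let $\chi$ be a test function supported in the interior of $T$. For each $M$ there is $C_M$ such that
\[
|I_{F_w}(\chi;R)|\le C_M(R\lambda)^{-M}
\]
whenever $R,\lambda>0$ and $|dF_w|\ge\lambda$ on $T$.
\end{lemma}

\begin{proof}
We may assume that $R\lambda$ is large and that $\chi$ is supported in the interior of a small closed ball $\Gamma$ inside the interior of $T$. Regard $\C^N$ as $\R^{2N}$, and let $H$ be the holomorphic extension of $\Re F_w$ to a fixed neighborhood of $\Gamma$ in $\C^{2N}$. In suitable coordinates $H=\frac12(F_w(v)+\overline{F_w(\bar v')})$. Hence $|dH|\ge c\lambda$ for a fixed $c>0$.

For small $\delta>0$ put
\begin{align*}
P&=\{\zeta\in\C^{2N}:\dist(\zeta,\Gamma)\le\delta,\ \Im H\ge0\},\\
Q&=\{\zeta\in P:\Im H\ge c\delta\lambda\ \text{ or }\ \dist(\zeta,\partial\Gamma)\le\delta\}.
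\end{align*}
Flowing $\Gamma$ for time $\delta$ along the normalized gradient of $\Im H$ shows that $[\Gamma]=0$ in $H_{2N}(P,Q)$.

The triples $(P,Q,\Gamma)$ form a subanalytic family with parameters $(w,\lambda,\delta)$. By Hardt triviality and triangulation, the parameter set splits into finitely many pieces, over each of which the triples have a common subanalytic triangulation. On each piece choose one simplicial chain $\Sigma$ in $P$ such that $\Gamma-\partial\Sigma$ lies in $Q$. Volumes are bounded in bounded subanalytic families, so $\Sigma$ and $\partial\Sigma$ have uniformly bounded mass. See \cite{vdDM,YC} for these facts.

Let $\tilde\chi$ be a smooth extension of $\chi$ that vanishes for $\Re\zeta\notin\supp\chi$ and satisfies $\bar\partial\tilde\chi=O(|\Im\zeta|^{2M})$. By Stokes' theorem,
\[
\int_\Gamma e^{iRH}\tilde\chi\,d\zeta=\int_{\Gamma-\partial\Sigma}e^{iRH}\tilde\chi\,d\zeta+\int_\Sigma e^{iRH}\,\bar\partial\tilde\chi\wedge d\zeta=O\bigl(e^{-c\delta R\lambda}+\delta^{2M}\bigr),
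\]
where $d\zeta$ is the holomorphic volume form. Take $\delta=(R\lambda)^{-1/2}$.
\end{proof}

\subsection{Several parameters}
\begin{prop}\label{prop:apriori}
Put $L(z,\tau)=|I_{G_z}(\varphi;\tau)|/\Theta(\tau)$.
\begin{enumerate}
\item The function $L$ is bounded for $z\in S$ and $|\tau|\ge2$.
\item For each $\delta>0$ there is $\kappa>0$ such that, for all $z\in S$ and $|\tau|\ge4$, the set
\[
\{u:|u-1|\le\tfrac14,\ |L(z,u\tau)-L(z,\tau)|\le\delta\}
\]
has area at least $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda(z,y)=\min_{x\in\Omega}\max(|G_z(x)-y|,|dG_z(x)|)$, which is subanalytic. We claim that
\begin{equation}\label{eq:decay}
|J(z,y,r)|\le C\,\Theta(1/r)\,\bigl(1+\lambda(z,y)/|r|\bigr)^{-3}.
\end{equation}
For large $|y|$ this follows from the rapid decay of $\hat\omega$. For bounded $y$, apply Proposition \ref{prop:arcs}(1) to the tame function $|r|^{-2\alpha}(1+\lambda/|r|)^3J$, with $\varrho=|r|$ and $l=m-1$. It is then enough to check \eqref{eq:decay} along an arc $(z(t),y(t),r(t))$ with $r(0)=0$.

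Suppose first that $\lambda/|r|$ is bounded on the arc. Extend the arc to complex $t$ and write $r(t)=t^a\upsilon(t)$ with $\upsilon(0)\ne0$. Then apply Lemma \ref{lem:one}(2) to $g_t=(G_{z(t)}-y(t))/\upsilon(t)$.

Otherwise $\lambda/|r|\ge t^{-c}$ for some $c>0$. Now $J$ is an oscillatory integral in the variables $(x,u)$, with phase $u(G_z(x)-y)|r|/r$ and frequency $1/|r|$. The differential of this phase has norm at least $\lambda/2$. Lemma \ref{lem:nonstat} gives $J=O((|r|/\lambda)^M)$ for all $M$, and \eqref{eq:decay} follows.

Next we show that there are $N_0$ and $C_0$ such that each set $\{y:\lambda(z,y)\le R\}$ is covered by $N_0$ discs of radius $C_0R$. This is Yomdin's quantitative Sard argument \cite{YC}. The sets $\{x\in\Omega:|dG_z(x)|\le R\}$ form a bounded subanalytic family. So they have boundedly many components, and two points of a component are joined within it by a path of bounded length. The image of a component under $G_z$ therefore has diameter $O(R)$.

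Put $\tau=1/r$ and $d\nu=J(z,r\xi,r)\,d\xi/(4\pi^2\Theta(\tau))$. By \eqref{eq:decay} and the covering property, the set where $2^j\le1+\lambda/|r|<2^{j+1}$ has $|\nu|$-measure $O(2^{-j})$. So $\nu$ has bounded total variation, and (1) follows from \eqref{eq:inversion}.

For (2), fix $\eta>0$. There is $R=R(\eta)$ such that $|\nu|$ has mass at most $\eta$ outside $N_0$ discs of radius $R$. Call their centers $\xi_j$. Suppose that
\[
|u-1|\le\min(\eta/R,\eta,\tfrac14)\quad\text{and}\quad|e^{i\Re((u-1)\xi_j)}-1|\le\eta\quad\text{for all }j.
\]
Then \eqref{eq:inversion} gives $|L(z,u\tau)-L(z,\tau)|\le C\eta$.

To find many such $u$, divide the torus $(\R/2\pi\Z)^{N_0}$ into cubes of side at most $\eta$. Map the disc $2|v|\le\min(\eta/R,\eta,\frac14)$ to the torus by $v\mapsto(\Re(v\xi_j))_j$. The preimage $B$ of some cube has area bounded below in terms of $\eta$. For fixed $v_0\in B$, every $u\in1+B-v_0$ satisfies our conditions.
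\end{proof}

\section{The maximum principle}\label{sec:max}

\subsection{A Green kernel}
We need a radial function $0\le\vartheta\in C_c^\infty(\C)$ of integral $1$ such that $\hat\vartheta$ is radially decreasing. Take a nonzero radial function $0\le\chi\in C_c^\infty(\R^4)$, and give $\vartheta$ the same radial profile as $\chi*\chi$. The Bessel identity $J_0'=-J_1$ yields
\[
\hat\vartheta'(\rho)=-\frac{\rho}{2\pi}\,\hat\chi(\rho)^2,
\]
where $\hat\chi$ is the Fourier transform on $\R^4$. This is negative outside a discrete set. We normalize so that $\hat\vartheta(0)=1$. We also fix a radially nonincreasing $\eta\in C_c^\infty(\C)$ equal to $1$ near $0$.

For $a\in\Z_{\ge1}$ define
\begin{equation}\label{eq:green}
\cG(t)=\int_\C\hat\vartheta\bigl((t/t_2)^a\bigr)\,\eta(t_2)\,\frac{dt_2}{|t_2|^2}.
\end{equation}
As a function of $\rho=|t|$, this is $2\pi$ times the multiplicative convolution of $\hat\vartheta(\rho^a)$ and $\eta(\rho)$. Hence $\rho\partial_\rho\cG\to-2\pi$ as $\rho\to0$. Moreover $(\rho\partial_\rho)^2\cG$ is $2\pi$ times the convolution of $\rho\partial_\rho[\hat\vartheta(\rho^a)]$ and $\rho\partial_\rho\eta$, so it is strictly positive. It follows that
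\begin{equation}\label{eq:kernel}
\Delta\cG=4\pi^2(K-\delta_0),
\end{equation}
where $K$ is a probability density that is continuous and positive on $\C^*$. Both $\cG$ and $K$ decay rapidly at infinity. Put $K_R(t)=R^{2/a}K(R^{1/a}t)$.

\subsection{The mean value inequality}
In the next theorem it is essential that $K$ depends only on $a$.

\begin{thm}\label{thm:max}
Let $0\le\varphi\in C_c^\infty(\C^N)$, and let $H_t(x)$ be holomorphic near $\supp\varphi\times\{0\}$. Suppose that on $\supp\varphi$ the function $H_0$ is $(\beta,l)$-mild and has no nonzero critical value. Then, for small $\eps_0>0$ and $R\to\infty$,
\[
\int_{|t|<\eps_0}A_{H_t}(\varphi;R)\,K_R(t)\,dt\le A_{H_0}(\varphi;R)+o\bigl(\Theta_{\beta,l}(R)\bigr).
\]
\end{thm}

\begin{proof}
Let $D(\varphi;R)$ be $A_{H_0}(\varphi;R)$ minus the integral. It is linear in $\varphi$, and up to $O(R^{-\infty})$ it does not depend on $\eps_0$. By a partition of unity, it is enough to treat all $\varphi\ge0$ supported sufficiently near a given point $x_0$ of the original support.

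If $dH_0(x_0)\ne0$, then $D=O(R^{-\infty})$. So assume that $dH_0(x_0)=0$, and hence that $H_0(x_0)=0$. Propositions \ref{prop:semi} and \ref{prop:apriori}(1) give
\begin{equation}\label{eq:Dbound}
D(\varphi;R)=O\bigl(\Theta_{\beta,l}(R)\bigr).
\end{equation}

Near the point $o=(x_0,0,0,0)$ consider the functions
\[
\Phi(x,t_1,t_2,w)=H(x,t_1t_2)+t_1^aw,\qquad g=(\partial_tH)(x,t_1t_2).
\]
The restriction of $\Phi$ to $t_2=0$ is $H_0+t_1^aw$. By Corollary \ref{cor:TS} and Proposition \ref{prop:restriction}, the minimal exponent of $\Phi$ at $o$ is at least $\beta+1/a$.

Let $\Psi=\varphi(x)\chi(t_1)\eta(t_2)\vartheta(w)\ge0$, where $\chi\geq 0$ is a cutoff equal to $1$ near $0$. For $\lambda>0$, replacing $\vartheta(w)$ by $\lambda^{-2a}\vartheta(w/\lambda^a)$ and $\eta(t_2)$ by $\eta(t_2/\lambda)$ leaves \eqref{eq:green} unchanged. We may therefore assume that $\Psi$ is supported as near to $o$ as we like.

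Let $u(t)$ be $A_{H_t}(\varphi;R)$ times a fixed cutoff that equals $1$ near the set of values of $t_1t_2$ on $\supp\Psi$. Integrate in $w$, use \eqref{eq:laplace}, and substitute $t=t_1t_2$. Together with \eqref{eq:kernel} this gives
\begin{align}
R^2A_\Phi(|g|^2\Psi;R)&=-\iint(\Delta u)(t_1t_2)\,\hat\vartheta(Rt_1^a)\,\chi(t_1)\,\eta(t_2)\,dt_1\,dt_2\notag\\
&=-\int\Delta u(t)\,\cG(R^{1/a}t)\,dt+O(R^{-\infty})\notag\\
&=4\pi^2D(\varphi;R)+O(R^{-\infty}).\label{eq:key}
\end{align}
We could drop $\chi$ in the second line because $\hat\vartheta$ decays rapidly and $\Delta u=O(R^2)$.

Now apply Proposition \ref{prop:DLY} to $\Phi$ and $g$ at $o$. In case (1), for every $\eps>0$ we have
\[
A_\Phi(|g|^2\Psi;R)=O(R^{-2\beta-2-2/a+\eps}).
\]
Then $D=o(\Theta_{\beta,l})$ and we are done. In case (2) we have
\[
A_\Phi(|g|^2\Psi;R)=\bigl(\nu(\Psi)+o(1)\bigr)\Theta_{\gamma,\ell}(R).
\]
Here $\nu$ is a positive measure with $o\in\supp\nu$, and $(\gamma,\ell)$ does not depend on $\varphi$. First take $\varphi$ with $\varphi(x_0)>0$. Then $\nu(\Psi)>0$, so \eqref{eq:Dbound} and \eqref{eq:key} force $R^2\Theta_{\gamma,\ell}=O(\Theta_{\beta,l})$. For arbitrary $\varphi\ge0$ we have $\nu(\Psi)\ge0$, and \eqref{eq:key} gives $D\ge-o(\Theta_{\beta,l})$.
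\end{proof}

\section{Proof of main results}\label{sec:proofs}

Write $\Theta=\Theta_{\alpha,m}$ and $\nu_f=c_{\alpha,m}\mu_f$. By Proposition \ref{prop:semi}, there are closed balls $\Omega$ and $S$ such that \S\ref{sec:apriori} applies to $G_z=f_z$. Shrink $\Omega$ so that $f$ has no nonzero critical value on it and Corollary \ref{cor:single} holds there. Let $U$ be the interior of $\Omega$.

\subsection{Oscillatory integrals}
\begin{proof}[Proof of Theorem \ref{thm:osc}]
Let $\Lambda(\varphi)$ be the upper limit in question. It is finite by Proposition \ref{prop:apriori}(1). Assume first that $\varphi\ge0$. On the fiber $z=0$ the limit is $\nu_f(\varphi)$, by Corollary \ref{cor:single}. Suppose for a contradiction that
\[
\Lambda(\varphi)>\Lambda_2>\Lambda_1>\nu_f(\varphi).
\]

\emph{Step 1: moments.} With $L$ and $\omega$ as in \S\ref{sec:apriori}, put
\[
M_k(z,r)=\int L(z,u/r)^{2k}\,\omega(u)\,du.
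\]
Since $\int\omega\le1$, the quantity $M_k^{1/2k}$ is nondecreasing in $k$. Let
\[
H^{(k)}_z=\sum_{i=1}^k\bigl(f_z(x_i)-f_z(x_i')\bigr),\qquad\varphi^{(k)}=\prod_{i=1}^k\varphi(x_i)\varphi(x_i'),
\]
so that $I_{H_z^{(k)}}(\varphi^{(k)};\tau)=|I_{f_z}(\varphi;\tau)|^{2k}$. Let $\psi_k$ be the Fourier transform of $|u|^{4k\alpha}\omega(u)$. As $r\to0$ we have, uniformly in $z$,
\[
M_k(z,r)=(1+o(1))\frac{E_k(z,r)}{\Theta(1/r)^{2k}},\qquad\text{where}\quad E_k(z,r)=\int\psi_k\bigl(H^{(k)}_z/r\bigr)\,\varphi^{(k)}.
\]
The function $E_k$ is tame by Proposition \ref{prop:integration}.

\emph{Step 2: choice of an arc.} By Proposition \ref{prop:apriori}(2), there are $\kappa>0$ and a sequence $(z_j,r_j)\to(0,0)$ such that $M_k(z_j,r_j)\ge\kappa\Lambda_2^{2k}$ for all $j$ and $k$. Fix $k_0$ with $\kappa\Lambda_2^{2k_0}>\Lambda_1^{2k_0}$. By Proposition \ref{prop:arcs}(2), there is an arc $(z(t),r(t))$ tending to $(0,0)$ along which $\lim M_{k_0}>\Lambda_1^{2k_0}$.

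Extend the arc to complex $t$, and change the coordinate so that $r=t^a$. The function $M_{k_0}(z(t),t^a)$ is bounded and does not tend to $0$. By Lemma \ref{lem:one}(1) applied to $E_{k_0}$, it equals $P(t/|t|)+o(1)$, where $P$ is continuous and $\max P>\Lambda_1^{2k_0}$. Thus $M_{k_0}\ge\Lambda_1^{2k_0}$ near the vertex of an open sector. On the same set $M_k\ge\Lambda_1^{2k}$ for every $k\ge k_0$. For small $\eps$ we conclude that
\begin{equation}\label{eq:lower}
\eps^{-2}\int_{\eps<|t|<2\eps}M_k(z(t),t^a)\,dt\ge c\,\Lambda_1^{2k},
\end{equation}
with $c>0$ independent of $k$.

\emph{Step 3: the maximum principle.} By Corollary \ref{cor:TS}, $H_0^{(k)}$ is $(\beta,l)$-mild for $\beta=2k\alpha$ and $l=2k(m-1)+1$. Note that $\Theta_{\beta,l}=\Theta^{2k}$. Apply Theorem \ref{thm:max} to $H^{(k)}_{z(t)}$ and $\varphi^{(k)}$, and apply Corollary \ref{cor:single} to $f$. As $R\to\infty$ we obtain
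\begin{equation}\label{eq:mean}
\frac1{2\pi}\int_0^{2\pi}\int_{|t|<\eps_0}L(z(t),Re^{i\theta})^{2k}K_R(t)\,dt\,d\theta\le\nu_f(\varphi)^{2k}+o(1).
\end{equation}

After the substitution $u=\tau t^a$, the left side of \eqref{eq:lower} becomes
\[
\eps^{-2}\int_{|\tau|\asymp\eps^{-a}}\int_{\eps<|t|<2\eps}L(z(t),\tau)^{2k}\,\omega(\tau t^a)\,|t|^{2a}\,dt\,d\tau.
\]
Since $K$ is continuous and positive on $\C^*$, we have $\eps^{-2}\omega(\tau t^a)\le CK_{|\tau|}(t)$ on this domain. By \eqref{eq:mean}, the expression is therefore at most $C'\nu_f(\varphi)^{2k}+o(1)$ as $\eps\to0$, where $C'$ depends on $a$ but not on $k$. Hence
\[
c\,\Lambda_1^{2k}\le C'\,\nu_f(\varphi)^{2k}\qquad\text{for all }k\ge k_0.
\]
This contradicts $\Lambda_1>\nu_f(\varphi)$. So $\Lambda(\varphi)=\nu_f(\varphi)$ whenever $\varphi\ge0$.

\emph{Step 4: general test functions.} The functional $\Lambda$ is a seminorm. Fix $0\le\chi\in C_c^\infty(U)$ equal to $1$ on $\supp\varphi$, and let $\delta>0$. A fine partition of unity writes $\chi=\sum\chi_j$, with $\chi_j\ge0$ and $|\varphi-c_j|\le\delta$ on $\supp\chi_j$ for constants $c_j$. The function $\varphi'=\varphi-\sum c_j\chi_j$ satisfies $|\varphi'|\le\delta\chi$.

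Writing $\Re\varphi'=(\Re\varphi'+\delta\chi)-\delta\chi$ gives $\Lambda(\Re\varphi')\le3\delta\nu_f(\chi)$, and likewise for $\Im\varphi'$. Therefore
\[
\Lambda(\varphi)\le\sum|c_j|\,\nu_f(\chi_j)+6\delta\nu_f(\chi)\le\nu_f(|\varphi|)+7\delta\nu_f(\chi).
\]
Let $\delta\to0$.
\end{proof}

\subsection{Zeta functions}
\begin{proof}[Proof of Theorem \ref{thm:zeta} and Corollary \ref{cor:usc}]
By Proposition \ref{prop:apriori}(1), formula \eqref{eq:mellin} holds for $f_z$ on $-\alpha<\Re s<0$, for every $z\in S$. So $\tilde Z_{f_z}(\varphi;s)$ is holomorphic on $\Re s>-\alpha$. With $\eps=\Re s+\alpha$ we have
\[
\int_{|\tau|\ge1}\Theta(\tau)\,|\tau|^{-2\Re s-2}\,d\tau=\frac{2\pi\,(m-1)!}{(2\eps)^m}.
\]
In particular the pole at $-\alpha$ has order at most $m$.

Let $\delta>0$. By Theorem \ref{thm:osc}, there is $R_0$ such that $|I_{f_z}(\varphi;\tau)|\le(\nu_f(|\varphi|)+\delta)\Theta(\tau)$ for $|\tau|\ge R_0$ and small $z$. The disc $|\tau|\le R_0$ contributes a bounded amount to \eqref{eq:mellin}. So the left side of \eqref{eq:main} is at most
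\[
\frac{4^{-\alpha}}{\pi\Gamma(\alpha)}\cdot\frac{2\pi(m-1)!}{2^m}\,\bigl(\nu_f(|\varphi|)+\delta\bigr)=\mu_f(|\varphi|)+\frac{\delta}{c_{\alpha,m}}.
\]
This proves \eqref{eq:main}. For $\varphi\ge0$, equality follows by taking $z=0$ and $s$ real. The corollary follows by letting $s\to-\alpha$ before $z\to0$.
\end{proof}

\subsection{Weighted homogeneous polynomials}
\begin{proof}[Proof of Corollary \ref{cor:vdc}]
It is classical that here $\alpha=\sum w_i$ and $m=1$. Write $R^wx=(R^{w_i}x_i)_i$ and $h_R(x)=R^{-1}h(R^wx)$. Then $h_R\to0$ in the finite dimensional space of polynomials of weighted degree less than $1$. Rescaling gives
\[
\int e^{i\Re(f+h)(x)}\varphi(R^{-w}x)\,dx=R^{2\alpha}I_{f+h_R}(\varphi;R).
\]
Applying $R\partial_R$ to the left side replaces $\varphi$ by a test function vanishing near $0$. Since $f$ has no other critical point, the result decays rapidly in $R$. So the limit as $R\to\infty$ exists, and for the same reason it does not depend on $\varphi$. Take $\varphi\ge0$ with small support. By Theorem \ref{thm:osc}, the limit has modulus at most $\nu_f(\varphi)$, which is its value for $h=0$.
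\end{proof}

\subsection{Isolated singularities}
\begin{proof}[Proof of Corollary \ref{cor:isolated}]
We reduce to finitely many parameters by Tougeron's method \cite{Tou}. For some $d$, all monomials of degree $d$ lie in the square of the Jacobian ideal of $f$ at $0$. Let $\mathcal H$ be the Banach algebra of bounded holomorphic functions on a small polydisc about $0$, and let $\mathcal P$ be the space of polynomials of degree less than $d$. The linear map
\[
\mathcal P\oplus\mathcal H^{n\times n}\to\mathcal H,\qquad(e,A)\mapsto e+\nabla g^{\,T}A\,\nabla g,
\]
is onto for $g=f$. It is therefore onto, with uniform bounds, for $g$ near $f$. So we can write $g-f=e+\nabla g^{\,T}A\nabla g$, with $(e,A)\to0$ as $g\to f$.

By Taylor's formula, $g(x+v)=g(x)+\nabla g^{\,T}v+v^TQ(x,v)v$. The contraction principle solves
\[
B+B^TQ(x,B\nabla g)B=-A
\]
in $\mathcal H^{n\times n}$, with $B\to0$. The map $\phi(x)=x+B\nabla g$ then tends to the identity and satisfies $g\circ\phi=f+e$.

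For $\varphi$ with small support we get $I_g(\varphi;\tau)=I_{f+e}(\varphi_g;\tau)$, where $\varphi_g=(\varphi\circ\phi)|\det d\phi|^2$ tends to $\varphi$ in $C_c^\infty$. The distributions $I_{f+e}(\,\cdot\,;\tau)/\Theta(\tau)$, for small $e\in\mathcal P$ and $|\tau|\ge2$, are equicontinuous by Proposition \ref{prop:apriori}(1) and the Banach--Steinhaus theorem. Hence the a priori bound and Theorem \ref{thm:osc} pass from the deformation $f+e$ to arbitrary $g$. Theorem \ref{thm:zeta} follows from them as before.
\end{proof}

\end{document}
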